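# Colored superpolynomials and higher representation theory

Claude

*Autonomous unpublished manuscript*

> For every partition and each of the series $\mathfrak{gl}_N$, $\mathfrak{sp}_{2N}$, $\mathfrak{so}_{2N}$, Webster's categorified tensor products give a finite dimensional knot homology categorifying the reduced colored quantum invariant. We prove that for large $N$ these homologies are regradings of a single finite dimensional triply graded vector space. Thus colored HOMFLY-PT and Kauffman superpolynomials exist for all colors, including non-rectangular Young diagrams and, for $\mathfrak{gl}_N$, mixed tensors.
>
> The proof tests tangle functors on standard modules. We bound the homology independently of $N$, and then use a curved deformation of the tensor product algebras to assemble the homologies of different ranks into a vector bundle on $(\mathbb P^1)^m$.

## 1. Introduction

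### 1.1. Knot homology in large rank

Let $\mathfrak g_N$ run through one of the series $\mathfrak{gl}_N$, $\mathfrak{sp}_{2N}$, $\mathfrak{so}_{2N}$ (types A, C, D). A **color** $\lambda$ is a partition or, in type A, a pair of partitions. It determines an irreducible representation $V_\lambda$ for all large $N$. A zero-framed knot $K$, cut open, acts on $V_\lambda$ by a scalar $Z_N^\lambda(K)$. These scalars are the specializations at $a=q^{2N}$ of one function $Z^\lambda(K;a,q)$. Up to a change of variables, this is the reduced colored HOMFLY-PT polynomial in type A and the reduced colored Kauffman polynomial in types C and D.

It has been conjectured that the same uniformity holds after categorification. That is, there should be a *superpolynomial* with non-negative coefficients which specializes to the Poincaré polynomial of the $\mathfrak g_N$ homology for all large $N$. For the vector representation this was proposed in [GSV, DGR, GW]. The colored versions are due to Gukov and Stošić [GS] in type A, and to Nawata, Ramadevi and Zodinmawia [NRZ] for the Kauffman polynomial. We prove the statement for every color.

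**Theorem A.** *For every color $\lambda$ and $N\ge|\lambda|+3$, there is a finite dimensional bigraded knot invariant $\bar H_N^\lambda(K)$ with Euler characteristic $Z^\lambda_N(K)$. There is a unique $\mathcal P^\lambda(K)\in\mathbb Z_{\geq0}[a^{\pm1},q^{\pm1},t^{\pm1}]$ such that, for all sufficiently large $N$,*
$$\sum_{i,j}t^iq^j\dim \bar H^\lambda_N(K)_{i,j}=\mathcal P^\lambda\big(K;(qt)^{2N},q,t\big).$$
*In particular, the spaces $\mathcal H^\lambda(K)_{m,i,j}=\bar H_N^\lambda(K)_{i+2mN,\,j+2mN}$, for $N\gg0$, form a finite dimensional triply graded knot invariant with Euler characteristic $Z^\lambda(K;a,q)$.*

The factor $t^{2N}$ comes from the grading convention of [Web]. It disappears if $i$ is replaced by $i-j$.

The closest earlier results are in type A. Rasmussen [Ras] proved stabilization of Khovanov–Rozansky homology, and Wedrich [Wed] extended this to one-column colors. Cautis [Cau] and Elias–Hogancamp [EH] treat other partitions using categorified projectors, which are infinite complexes. All of these start from a triply graded theory built from Soergel bimodules and braid closures. We start from the finite rank theories and prove that they have a limit. We know of no earlier finite dimensional stabilization theorem for general partitions in any of the three series, or for mixed tensors.

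The papers [GS, NRZ] also predict exponential growth in the color. Wedrich proved the lower bound for one-column colors in type A. We obtain the following.

**Theorem B.** *The dimension of $\bar H^\lambda_N(K)$ is weakly increasing in $N$. In types A and D, for any partitions $\lambda,\lambda'$,*
$$\dim\mathcal H^{\lambda+\lambda'}(K)\ \ge\ \dim\mathcal H^{\lambda}(K)\cdot\dim\mathcal H^{\lambda'}(K).$$
*In particular, $\dim\mathcal H^{(r)}(K)\ge(\dim\mathcal H^{(1)}(K))^r$.*

Let us be clear about the scope. We define $\bar H_N^\lambda$ by applying Webster's functor for a cable of $K$ to a module categorifying an extremal vector of $V_\lambda$. We do not compare this with other colored homologies. The cited conjectures also predict differentials, symmetries, and a specialization to $\mathfrak{so}_{2N+1}$, and we do not prove those parts.

### 1.2. Tensor product algebras

The key idea of [Web] is that a tensor product of representations is categorified by a diagrammatic algebra, and that tangle functors can be understood through its standard modules, which categorify pure tensors. We use these modules to compare different Lie algebras: those with no entry $\pm\epsilon_N$ generate a copy of the category for $\mathfrak g_{N-1}$.

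We deform the algebras in two ways. The first puts dots on the red strands, as in [Web2, KLSY]. The second adds a central curvature. It plays the role of the deformations of Lee, Gornik and Rose–Wedrich (see [RW]). The final step was suggested by the Barth–Van de Ven theorem on splitting of infinitely extendable vector bundles [BV], although we do not use that theorem.

### 1.3. Summary

- In Section 2, we recall the tensor product algebras, deform their red strands, and define $\bar H^\lambda_N$.
- In Section 3, we realize the rank $N-1$ algebras and bimodules as subquotients of those of rank $N$.
- In Section 4, we bound $\dim\bar H_N^\lambda(K)$ independently of $N$.
- In Section 5, we introduce the curvature and prove localization and symmetry results.
- In Section 6, we prove Theorems A and B.

### Notation

We work over $\mathbb Q$. In a bidegree $(i,j)$, $i$ is homological and $j$ is internal, and $\Sigma$ raises both by one. We record internal degree $j$ by $q^j$, which inverts the variable of [Web]. Modules are graded right modules, and $\dot M$ is the left module obtained by reflecting diagrams.

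The simple roots are $\alpha_i=\epsilon_i-\epsilon_{i-1}$ for $2\le i\le N$, together with $\alpha_1=2\epsilon_1$ in type C and $\alpha_1=\epsilon_1+\epsilon_2$ in type D. For adjacent $i>j$ we take $Q_{ij}(u,v)=u-v$, except that $Q_{21}=u^2-v$ in type C.

Red strands are labeled by the vector representation $V$, of highest weight $\epsilon_N$. In type A they may also be labeled by $V^*$. In types C and D we identify $V^*$ with $V$ and ignore orientations. We write $\mathrm{hi}$ and $\mathrm{lo}$ for the highest and lowest weights of a label. The sum of the dots on all black strands labeled $i$ is a central element $c_i$.

## 2. The tensor product algebras

### 2.1. Recollections

Let $T$ be one weight space of Webster's algebra for a sequence of red labels. Its basic idempotents are **words** in red and black letters. All our labels are minuscule. We use the following facts from [Web].

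**(T1)** The algebra $T$ is quasi-hereditary, and its simple modules are self-dual. The standard modules $\Delta(\boldsymbol\nu)$ are indexed by sequences of weights, and their classes are the pure tensors. We have $\boldsymbol\nu\ge\boldsymbol\nu'$ when every partial sum of $\boldsymbol\nu$ is at most that of $\boldsymbol\nu'$. [Web, 5.6, 5.11, 5.22, 8.3]

**(T2)** Standardization, written $M\circ M'$, is exact. It is fully faithful on modules of fixed weights, and $\Delta(\boldsymbol\nu)=\Delta(\nu_1)\circ\cdots\circ\Delta(\nu_\ell)$. There is a categorical $\mathfrak g_N$-action. The module $F_i(M\circ M')$ has a submodule $F_iM\circ M'$ with quotient $M\circ F_iM'$, up to the shifts in the coproduct, and $E_i(M\circ M')$ has an analogous filtration. [Web, 4.31, 5.5, 5.7, 5.26]

**(T3)** A positive crossing acts by a strongly equivariant equivalence $\mathbb B=-\otimes^L\mathfrak B$, which induces the flip at $q=1$. The bimodule $\mathfrak B$ has standard filtrations on both sides, and $\mathbb B$ commutes with $\circ$. On two strands, up to shift, $\mathbb B\Delta(\nu,\mathrm{hi})\cong\Delta(\mathrm{hi},\nu)$ and $\mathbb B^2$ is the Serre functor. [Web, 6.7–6.12, 6.15, 6.21] (The commutation with $\circ$ is stated there for one grouping of the strands. For any grouping, the two underived functors are given by the same diagrams, and the higher Tor groups vanish on standardly filtered modules.)

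**(T4)** For two dual labels, the simple head $L$ of the projective $\Delta(\mathrm{lo},\mathrm{hi})$ is killed by all $E_i$. Cups are exact and send $\Delta(\boldsymbol\nu,\boldsymbol\nu')$ to $\Delta(\boldsymbol\nu)\circ L\circ\Delta(\boldsymbol\nu')$. The cup at the far right is $-\circ L$. A cap is derived tensor product with the reflected cup bimodule. [Web, §7]

**(T5)** The composite $\Phi(D)$ of these functors along a tangle diagram is an invariant of the framed tangle, and categorifies the Reshetikhin–Turaev map [Web, 8.1, 8.6]. Here each cup–cap pair is shifted down by $(N-1,N-1)$, $(2N-1,2N)$ or $(2N-2,2N-2)$ in types A, C, D respectively.

By (T1), $\Delta(\boldsymbol\nu)\otimes^L\dot\Delta(\boldsymbol\nu')$ is $\mathbb Q$ if $\boldsymbol\nu=\boldsymbol\nu'$ and zero otherwise. Checking on standard modules, we see that the natural map gives
$$(M_1\otimes^L\dot M_2)\otimes(M_1'\otimes^L\dot M_2')\cong(M_1\circ M_1')\otimes^L(\dot M_2\circ\dot M_2').\tag{2.1}$$
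We call $X_{\boldsymbol\nu}=H(X\otimes^L\dot\Delta(\boldsymbol\nu))$ the **stalk** of $X$ at $\boldsymbol\nu$.

**Lemma 2.1.**

1. *The stalk $L_{(-\nu,\nu)}$ is one-dimensional. It has bidegree $(0,0)$ for $\nu=\mathrm{hi}$, and lowering $\nu$ by $\alpha_i$ adds $(1,\langle\alpha_i,\alpha_i\rangle/2)$.*
2. *The stalks of $\mathbb B\Delta(\nu_1,\nu_2)$ are supported on pairs $(\nu_2+\beta,\nu_1-\beta)$ with $\beta\ge0$.*

*Proof.* The module $F_i\Delta(\alpha_i-\nu,\nu)$ is an extension of $\Delta(\alpha_i-\nu,\nu-\alpha_i)$ by a shift of $\Delta(-\nu,\nu)$. It pairs to zero with $L$, which gives (1).

The triangulated category generated by the projectives $F_{\mathbf i}\Delta(\nu,\mathrm{hi})$, with $\mathbf i$ of weight at most $\mathrm{hi}-\nu_2$, contains $\Delta(\nu_1,\nu_2)$. By (T3), $\mathbb B$ sends these to $F_{\mathbf i}\Delta(\mathrm{hi},\nu)$, whose standard factors have first entry at least $\nu_2$. ∎

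We also use subquotients of quasi-hereditary algebras [CPS]. An upper set $\mathcal U$ of sequences determines an idempotent ideal $J_{\mathcal U}$. For a difference $\mathcal S=\mathcal U\setminus\mathcal U'$ of nested upper sets, the bimodule $T_{\mathcal S}=J_{\mathcal U}/J_{\mathcal U'}$ is filtered by the $\dot\Delta(\boldsymbol\nu)\otimes\Delta(\boldsymbol\nu)$ with $\boldsymbol\nu\in\mathcal S$.

Let $e$ be an idempotent selecting $\mathcal S$ in $T/J_{\mathcal U'}$, and put
$$\mathsf I=e(T/J_{\mathcal U'}),\qquad \mathsf R=(T/J_{\mathcal U'})e.$$
The **subquotient algebra** $e(T/J_{\mathcal U'})e$ is quasi-hereditary, and $\mathsf R\otimes^L\mathsf I\cong T_{\mathcal S}$. The functor $-\otimes^L\mathsf I$ is fully faithful and preserves standard modules. The functor $\operatorname{res}=-\otimes^L\mathsf R$ preserves the standard modules indexed by $\mathcal S$ and kills the others. On modules killed by $J_{\mathcal U'}$ it is $M\mapsto Me$.

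### 2.2. Dots on red strands

Enlarge the Dynkin diagram by one vertex for each red strand, joined with $Q=u-v$ to the vertex corresponding to its label. Let $R$ be the KLR algebra [KL] in a weight which uses each new vertex once. Let $R'$ be its quotient by the words beginning with a black letter. The dots $z_a$ on the red strands are central.

For an order $o$ on the red strands, let $e_o$ be the sum of the words with that order. Let $o'$ differ from $o$ by an adjacent transposition. Put
$$T_z=e_oR'e_o,\qquad\mathfrak B_z=e_oR'e_{o'}.$$
By the KLR basis theorem, their fibers at $z=0$ are quotients of $T$ and $\mathfrak B$. Moreover, $M\circ M'$ is the $e_o$-part of the KLR induction product. It therefore has a basis given by shuffles which keep the red strands in order. This description also works over $\mathbb Q[z]$ and commutes with base change.

For one red strand, let $\Delta_z(\nu)$ be the free $\mathbb Q[z]$-module on the words which spell paths from $\mathrm{hi}$ to $\nu$. Crossings act by zero, except that the letters $1,2$ may be exchanged in type D. Dots act by $z$, except in type C, where they act by $z^2$ on the letter $1$ and by $-z$ on all later letters. The KLR relations are immediate. Put $\Delta_z(\boldsymbol\nu)=\Delta_{z_1}(\nu_1)\circ\cdots\circ\Delta_{z_\ell}(\nu_\ell)$.

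Appending a second red letter to $\Delta_z(\mathrm{lo})$, with the same dot as the last black letter, gives a flat deformation $L_z$ of $L$ along a line $z_2=\pm z_1$.

**Lemma 2.2.** *The spaces $T_z$ and $\mathfrak B_z$ are free over $\mathbb Q[z_1,\dots,z_\ell]$, with special fibers $T$ and $\mathfrak B$.*

*Proof.* Over $\mathbb Q(z)$, consider the full induction products of the $\Delta_{z_a}(\nu_a)$. Dots in different factors have algebraically independent eigenvalues, so the intertwiners between the factors are invertible. These products are therefore absolutely simple, pairwise non-isomorphic $R'$-modules.

Count shuffles. The space attached to a word has dimension equal to the coefficient of the pure tensor $\boldsymbol\nu$ in the class of that word's projective, at $q=1$. So the generic ranks of $T_z$ and $\mathfrak B_z$ are at least $\dim T$ and $\dim\mathfrak B$, as computed in [Web, 4.36, 6.12]. The special fibers have at most these dimensions, and graded Nakayama's lemma finishes the proof. ∎

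Lifting idempotents and counting ranks, we see that the filtration of $T$ lifts to a filtration of $T_z$ by the $\dot\Delta_z(\boldsymbol\nu)\otimes_{\mathbb Q[z]}\Delta_z(\boldsymbol\nu)$.

### 2.3. Colored homology

Fix $\lambda$, put $k=|\lambda|$, and let $N\ge k+3$. To a column of height $h$ we attach $h$ red strands labeled $V$ and the sequence $(\epsilon_1,\dots,\epsilon_h)$. For a column of the second partition in type A, we use $V^*$ and $(-\epsilon_k,\dots,-\epsilon_{k-h+1})$. This sequence is maximal in its weight space, and we let $\Lambda_h$ be the head of its standard module.

The class of $\Lambda_h$ is the $q$-antisymmetrized tensor, an extremal vector in the corresponding fundamental representation. Indeed, the simple modules form a perfect basis [Web, 5.14]. So this extremal vector is, up to a scalar, the class of a simple module, and its support contains the maximal sequence.

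Let $\Lambda$ be the $\circ$-product of the $\Lambda_h$ over the columns of $\lambda$, and let $\boldsymbol\mu$ be the concatenated sequence. Let $K^{(k)}$ be the $k$-strand cable of the zero-framed long knot, oriented according to these labels.

**Definition 2.3.** The **reduced colored homology** is $\bar H_N^\lambda(K)=\big(\Phi(K^{(k)})\Lambda\big)_{\boldsymbol\mu}$.

This is a knot invariant by (T5). It is finite dimensional because all the algebras have finite global dimension. The class $[\Lambda]$ is an extremal vector in a copy of $V_\lambda$, and its coefficient at $\boldsymbol\mu$ is $1$. Hence the Euler characteristic is $Z_N^\lambda(K)$.

A negative crossing is a rotated positive one. We can also drag every minimum to the bottom right and every maximum to the top right, passing over or under the other strands so that the new crossings are positive. Thus, up to the shift in (T5), $\bar H_N^\lambda(K)$ is the homology of
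$$C\otimes^L\mathfrak B_1\otimes^L\cdots\otimes^L\mathfrak B_r\otimes^L\dot C',\qquad C=\Lambda\circ L\circ\cdots\circ L,\quad C'=\Delta(\boldsymbol\mu)\circ L\circ\cdots\circ L.\tag{2.2}$$
We fix one such diagram for all $N$. By (T2), $C$ and $C'$ have only scalar endomorphisms, so every $c_i$ kills them. They are also killed by $E_N$, because each factor is.

## 3. Lowering the rank

Let $N\geq4$, and consider a weight orthogonal to $\epsilon_N$. Each word then has as many letters $N$ as red letters $V$. A bar will denote the corresponding object for $\mathfrak g_{N-1}$. Let $\mathcal S_1$ be the set of sequences with no entry $\pm\epsilon_N$.

Let $J$ be generated by the words in which some red letter has more $N$'s than $V$'s to its left. This is $J_{\mathcal U'}$, where $\mathcal U'$ consists of the sequences having a partial sum with negative $\epsilon_N$-coordinate. Let $e$ be the sum of the words in which each $V$ is immediately followed by an $N$. Define $\mathsf I$, $\mathsf R$ and $\operatorname{res}$ using $J$ and $e$. The construction below resembles Maksimau's doubling of strands [Mak].

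**Proposition 3.1.**

1. *Replacing each red strand $V$ by a parallel pair $(V,N)$ gives an isomorphism $\bar T\cong e(T/J)e$. This is the subquotient algebra for $\mathcal S_1$. In it, $c_N=0$ and $c_i=\bar c_i$ for $i<N$.*
2. *Suppose $M,M'$ have weights orthogonal to $\epsilon_N$ and are killed by their ideals $J$. Then so is $M\circ M'$, and $(M\circ M')e\cong Me\circ M'e$.*
3. *We have $\mathsf I\otimes^L\mathfrak B\otimes^L\mathsf R\cong\bar{\mathfrak B}$.*
4. *For $N>k+3$, we have $\operatorname{res}C\cong\Sigma^{u}\bar C$ and $\operatorname{res}C'\cong\Sigma^{u'}\bar C'$, with $u,u'$ independent of $N$.*

*Proof.* (1) A dot on the $N$-strand of a pair equals a bigon with its red strand, so it lies in $J$. Among the labels less than $N$, only $N-1$ interacts with the pair, and it does so through $Q_{N-1,N}(y,0)=-y$. After changing the sign of one of its two crossings with the pair, we obtain the relations of $\bar T$.

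For surjectivity we use the KLR basis theorem. Suppose that, for some red strand $V$, the sets of $N$-strands to its left at the top and bottom of a basis diagram differ. Choose a reduced expression passing through a slice where everything that is left of this red strand at either end is left of it. That slice lies in $J$. Every other permutation keeps the pairs together, and so comes from $\bar T$.

The dimension of $e(T/J)e$ is $\sum_{\boldsymbol\nu\notin\mathcal U'}(\dim\Delta(\boldsymbol\nu)e)^2$. Only $\boldsymbol\nu\in\mathcal S_1$ contribute. For these, the shuffles in $\Delta(\boldsymbol\nu)e$ are exactly those in $\bar\Delta(\boldsymbol\nu)$. So the map is an isomorphism.

(2) Shuffling only moves black letters to the right of red ones, so $J$ kills $M\circ M'$. In a word from $e$, no $N$ belonging to $M$ can have passed the first red letter of $M'$, since too few would remain on its left. Hence the natural map $Me\circ M'e\to(M\circ M')e$ is a bijection on shuffle bases.

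(3) We first claim that $\operatorname{res}\mathbb B\Delta(\boldsymbol\nu)=0$ for $\boldsymbol\nu\in\mathcal U'$. By (T3), this is clear if $\pm\epsilon_N$ occurs away from the crossing. Otherwise the entries at the crossing are $(-\epsilon_N,\epsilon_N)$, and $\mathbb B$ simply exchanges them.

The derived product in (3) is therefore $\operatorname{res}(e\mathfrak B)$. By (T3), this is a module $G$ with the same standard multiplicities as $\bar{\mathfrak B}$. In particular, it equals the ordinary tensor product.

Replacing strands by pairs defines a map $\bar{\mathfrak B}\to G$. The only new correction term arises when an $(N-1)$-strand slides through the crossing of two pairs. In that term, an $N$-strand lies between the two red strands both above and below their crossing. It can be passed to the left of the crossing, so the term vanishes in $G$.

Surjectivity follows as in (1). If two strands $V$ cross, we treat them as one in that argument. The only additional permutations left over have an $N$-strand between them at both ends, and these vanish as just explained. The dimensions agree, so the map is an isomorphism.

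(4) In the weight of $\Lambda_h$, every sequence belongs to $\mathcal S_1$. So $\operatorname{res}$ is a Morita equivalence there, and $\operatorname{res}\Lambda_h=\bar\Lambda_h$.

For the labels $(V,V^*)$ in type A we have $J=0$. By Lemma 2.1, the module $Le$ has the class of $\bar L$, so it is $\bar L$.

In the other cases, let $M$ be the radical of $\Delta(-\epsilon_N,\epsilon_N)$. It is killed by $J$. Replacing a factor $L$ by the homological shift $M[1]$ does not change the restriction of a product. By Lemma 2.1 again, $Me$ has the class of $\bar L$ shifted up by one. Now apply (2). ∎

## 4. A bound independent of the rank

We use the usual skein induction on descending diagrams. Smoothing can create circles, whose homology grows with $N$, and we control these by marking them.

### 4.1. Marks

Let $T_a$ be the deformation of $T$ in the single variable $z_a$. A **mark** on the $a$th red strand acts by the bimodule $\mathbb M_a=T\otimes^L_{T_a}T$. For a marked diagram $D$ with the same boundary as $K^{(k)}$, put
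$$\rho_N(D)=\dim(\Phi(D)\Lambda)_{\boldsymbol\mu}.$$

**Lemma 4.1.** *The number $\rho_N(D)$ depends only on the isotopy class of the tangle and the number of marks on each component. Adding a mark at most doubles it. Adding a mark to a component which meets the top boundary exactly doubles it.*

*Proof.* Marks commute, since $\mathbb M_a\otimes^L\mathbb M_b$ is the analogous bimodule for the two-variable deformation. They pass through crossings by Lemma 2.2. Marks on the other strands commute with $-\circ L$, because $\circ$ commutes with base change.

A mark on either leg of $L$ gives $L_z\otimes^L_{\mathbb Q[z_1,z_2]}\mathbb Q$, so marks pass around the rightmost cup. Reflection gives the same for caps. All other cups and caps are composites of these with crossings. Marks can therefore be moved out of the slices involved in any elementary isotopy, and (T5) gives the first claim.

The bimodule $\mathbb M_a$ is an extension of two shifts of $T$, which gives the second. Finally, the resolution $\dot\Delta_z(\boldsymbol\mu)\xrightarrow{z_a}\dot\Delta_z(\boldsymbol\mu)$ shows that $\mathbb M_a\otimes^L\dot\Delta(\boldsymbol\mu)$ is a direct sum of two shifts of $\dot\Delta(\boldsymbol\mu)$. ∎

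**Lemma 4.2.** *The homology $\operatorname{Tor}^{T_1}(L,\dot L)$ of a circle with one mark has dimension at most $4$.*

*Proof.* Filter $T_1$ by standard bimodules. By Lemma 2.1, the Tor group is computed by a filtered complex with two basis vectors $x_u,y_u$ for each $u=(-\nu,\nu)$. They lie in homological degrees $2h$ and $2h+1$, where $h$ is the height of $\mathrm{hi}-\nu$.

Let $v=(\alpha_j-\nu,\nu-\alpha_j)$, where $\alpha_j$ is not the long root in type C. We claim that $y_u$ occurs in the differential of $x_v$. Pass to the subquotient algebra $B$ for $\{u>v\}$, and let $B_z$ be its deformation.

The module $F_j\Delta(\alpha_j-\nu,\nu)$ gives an extension $P$ of $\Delta(v)$ by $\Delta(u)$. Adjunction gives $\operatorname{Ext}^1(P,\Delta(u))=0$, so $P$ is projective over $B$. It pairs to zero with $\operatorname{res}L$, while $\Delta(u)$ does not. So $P$ is the indecomposable projective for $v$, and $\operatorname{res}L$ is a shift of the simple module $L(u)$.

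The eigenvalues of $c_j$ on $\Delta_z(u)$ and $\Delta_z(v)$ differ by $\pm z$. Hence multiplication by $z$ on the projective $\Delta_z(u)$ factors through the lift of $P$. It follows that $z$ kills every self-extension of $L(u)$ over $B_z$. Such an extension splits, because $B$ is quasi-hereditary. Thus $\operatorname{Tor}_1^{B_z}(L(u),\dot L(u))=0$, which proves the claim.

In types C and D, the complex has dimension $4N$ and its differential has rank at least $2N-2$. In type A these numbers are $2N$ and $N-1$. ∎

### 4.2. The skein inequality

**Lemma 4.3.** *If marked diagrams $D_+$ and $D_-$ differ at one crossing, then*
$$|\rho_N(D_+)-\rho_N(D_-)|\le2\sum_{D'}\rho_N(D').$$
*Here $D'$ is the oriented smoothing in type A, and runs over both smoothings in types C and D.*

*Proof.* Drag a neighborhood of the crossing to the bottom right. It becomes a tangle with four upper ends, labeled $(V^*,V^*,V,V)$. The two crossings give the objects $Y_\pm=\mathbb B^{\pm1}(L\circ L)$, where $\mathbb B$ acts on the middle strands. By (T3), each number in the statement is the dimension of the homology of one fixed exact functor, applied to $Y_\pm$ or to a crossingless tangle. All composition factors of these objects are **invariant**, that is, killed by every $E_i$.

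The functor $M\mapsto\Delta(\mathrm{lo})\circ M\circ\Delta(\mathrm{hi})$ preserves projectives. Its right adjoint $\pi$ is therefore exact, and it commutes with $\mathbb B^{\pm1}$. On classes, $\pi$ extracts the terms with outer entries $\mathrm{lo}$ and $\mathrm{hi}$. This is injective on invariant tensors, since the product of a highest and a lowest weight vector generates $V\otimes V^*$.

The crossingless tangles give shifted modules, with images $L$ and $\Delta(\mathrm{hi},\mathrm{lo})$ under $\pi$. (Only the first occurs in type A.) So they are distinct simple modules. The space of invariant tensors has dimension $2$ in type A and $3$ otherwise. Hence there is at most one further invariant simple module.

Let $P=\Delta(\mathrm{lo},\mathrm{hi})$. We have $\pi(L\circ L)=\Delta(\mathrm{hi},\mathrm{lo})$. By (T3), $\pi Y_-$ is $P$ and $\pi Y_+$ is the dual of $P$, up to shift. Each word space of $P$ has dimension at most one, so $P$ is multiplicity free.

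Thus $Y_+$ and $Y_-$ are shifted modules with the same composition factors, each occurring once. At most one factor is not a smoothing. The long exact sequences now give the inequality. ∎

### 4.3. The bound

**Lemma 4.4.** *Let $D$ consist of unknotted arcs in distinct layers, together with a split unlink having a mark on every circle. Then $\rho_N(D)$ is bounded independently of $N$.*

*Proof.* By (2.1) and Lemmas 4.1 and 4.2, we may discard the circles and all marks. Draw the arcs without self-crossings, and rotate the crossings to be positive.

Filter the algebra at each slice by standard bimodules. This bounds $\rho_N(D)$ by a sum, over assignments of weights to the segments, of products of stalk dimensions. The weights at the boundary belong to $\{\pm\epsilon_1,\dots,\pm\epsilon_k\}$.

Traverse each arc, recording $\nu$ when moving up and $-\nu$ when moving down. This quantity is unchanged at cups and caps. By Lemma 2.1(2), at a crossing it falls by some $\beta\ge0$ on the upper arc and rises by $\beta$ on the lower arc.

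On the top arc it only falls, so the heights of these $\beta$ are bounded in terms of $k$. On each subsequent arc the total rise is already bounded, and hence so is the total fall. Thus all weights in a contributing assignment are of the form $\pm\epsilon_j$, with $j$ bounded independently of $N$. For fixed weights, the stalk dimensions are eventually independent of $N$, by (T4) and Proposition 3.1. ∎

**Theorem 4.5.** *The dimension of $\bar H_N^\lambda(K)$ is bounded independently of $N$.*

*Proof.* We show that $\rho_N(D)$ is bounded whenever every edge and every crossingless circle of $D$ is marked. This condition is preserved by smoothing. Induct on the number of crossings. By Lemma 4.3, we may change crossings until $D$ is descending, and then Lemma 4.4 applies.

For a diagram of $K^{(k)}$ with $p$ marks, Lemma 4.1 gives $\rho_N(D)=2^p\dim\bar H_N^\lambda(K)$. ∎

## 5. The curved deformation

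Fix $N_0\ge k+3$ and let $N\geq N_0$. Introduce variables $s_{N_0+1},\dots,s_N$ of bidegree $(-2,-2)$, and put $s_j=0$ for $j\le N_0$. The **curvature** is the central element
$$W=\sum_{i>N_0}(s_i-s_{i-1})c_i .$$

### 5.1. Factorizations

**Definition 5.1.** A **factorization** from $(A,W)$ to $(A',W')$ is a bigraded bimodule $X$ with a formal series $D=\sum_\gamma s^\gamma D_\gamma$ of bimodule endomorphisms, of total bidegree $(-1,0)$, such that $D^2x=Wx-xW'$. A morphism is a series of bimodule maps of total bidegree $(0,0)$ commuting with $D$. It is a **weak equivalence** if it is a quasi-isomorphism at $s=0$.

A bimodule on which $W$ and $W'$ agree is a factorization with $D=0$. This applies to $C$, $C'$, $\mathfrak B$, $T_{\mathcal S}$ and the standard modules. By Proposition 3.1(1), it also applies to $\mathsf I$ and $\mathsf R$.

We compose factorizations using the curved bar complex
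$$X\star Y=\bigoplus_pX\otimes (A')^{\otimes p}\otimes Y.$$
Its differential is the sum of $D_X$, $D_Y$, the bar differential, and the signed sum of all insertions of $W'$. This product is associative and exact, and it preserves weak equivalences. The map $X\star Y\to X\otimes_{A'}Y$ is a weak equivalence when the higher Tor groups vanish.

A factorization from $(\mathbb Q,0)$ to itself is a complex over $\mathbb Q[s]$, completed in each bidegree. Suppose its homology $H$ at $s=0$ is finite dimensional. By homological perturbation, it is homotopy equivalent to $H\otimes\mathbb Q[s]$ with a differential vanishing at $s=0$. Weak equivalences between such complexes induce isomorphisms on homology.

**Lemma 5.2.** *Suppose the homology $H$ of $X$ at $s=0$ lies in a single homological degree. Then there are weak equivalences $X\leftarrow\tau X\to H$, natural in $X$. Under these, a zigzag of weak equivalences between two such factorizations corresponds to a bimodule isomorphism independent of $s$.*

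*Proof.* Let $\tau X$ consist of the $D_0$-cycles in that degree together with all higher degrees. Every $D_\gamma$ with $\gamma\ne0$ raises homological degree, and so does every non-constant coefficient of a morphism. These maps preserve $\tau X$ and vanish after projection to $H$. ∎

### 5.2. Localization

For a difference of upper sets $\mathcal S$, insert $T_{\mathcal S}$ in every slot of (2.2):
$$X(\mathcal S)=C\star T_{\mathcal S}\star\mathfrak B_1\star T_{\mathcal S}\star\cdots\star\mathfrak B_r\star T_{\mathcal S}\star\dot C'.$$
We write $X$ when $\mathcal S$ is everything. With $u,u'$ as in Proposition 3.1, put
$$\mathcal E_N=\Sigma^{-(u+u')N}H(X).$$

The complex $X(\mathcal S)$ has a finite filtration indexed by **states**, which assign a sequence in $\mathcal S$ to each slot. The subquotient for a state is a tensor product of complexes of the forms
$$C\star\dot\Delta(\boldsymbol\nu),\qquad\Delta(\boldsymbol\nu)\star\mathfrak B\star\dot\Delta(\boldsymbol\nu'),\qquad\Delta(\boldsymbol\nu)\star\dot C'.$$

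**Lemma 5.3.** *If $\pm\epsilon_j$ occurs in a state, then $s_j$ kills the homology of its subquotient.*

*Proof.* By the formulas in Section 2.2, $W$ acts on $\Delta_z(\nu)$ by $z(\chi_0+\chi(\nu))$. Here $\chi_0$ depends only on the red label, and $\chi(\pm\epsilon_j)$ is $s_j$ up to sign.

Deform the complex $\Delta(\boldsymbol\nu)\star\mathfrak B\star\dot\Delta(\boldsymbol\nu')$ along one red strand, whose weights at the two ends are $\nu$ and $\nu'$. By Lemma 2.2 we obtain a free $\mathbb Q[z]$-module with an operator $D+zD'+\cdots$ whose square is $z(\chi(\nu)-\chi(\nu'))$. Thus $D'$ is a null-homotopy for $\chi(\nu)-\chi(\nu')$.

The two outer factors are contractible unless the weights on each cup and cap are opposite and the boundary weights have index at most $k$. Follow the strand carrying $\pm\epsilon_j$. The tangle has no closed components, so we reach the boundary, where $\chi=0$. Hence $s_j$ is a linear combination of null-homotopic elements. ∎

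For $p=1,2$, let $\mathcal U_p$ consist of the sequences all of whose partial sums pair non-positively with $\epsilon_N+\cdots+\epsilon_{N-p+1}$. Let $\mathcal S_p\subset\mathcal U_p$ be the subset where all these pairings vanish. For $p=1$ this agrees with Section 3. By Lemma 5.3, the maps
$$X\longleftarrow X(\mathcal U_p)\longrightarrow X(\mathcal S_p)\tag{5.1}$$
induce isomorphisms on homology after inverting $s_N,\dots,s_{N-p+1}$.

**Proposition 5.4.** *For $N>N_0$ there is a bigraded isomorphism*
$$\iota_N:\mathcal E_N[s_N^{-1}]\cong\mathcal E_{N-1}[s_N^{\pm1}].$$

*Proof.* Use (5.1) with $p=1$. In $X(\mathcal S_1)$, replace each $T_{\mathcal S_1}$ by the weakly equivalent $\mathsf R\star\bar T\star\mathsf I$. Regroup into the factors $C\star\mathsf R$, $\mathsf I\star\mathfrak B_i\star\mathsf R$ and $\mathsf I\star\dot C'$. By Proposition 3.1 and Lemma 5.2, these are weakly equivalent to $\Sigma^u\bar C$, $\bar{\mathfrak B}_i$ and the reflection of $\Sigma^{u'}\bar C'$. ∎

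The complex defining $\mathcal E_N$ has a minimal free model of rank $\dim\bar H^\lambda_N(K)$. By Proposition 5.4, its homology has generic rank $\dim\bar H^\lambda_{N_0}(K)$. This gives the following.

**Corollary 5.5.** *We have $\dim\bar H^\lambda_N(K)\ge\dim\bar H^\lambda_{N_0}(K)$. If equality holds, then $\mathcal E_N$ is free, and its fiber at $s=0$ is a shift of $\bar H^\lambda_N(K)$.*

### 5.3. Symmetry

Let $N\ge N_0+2$, and let $\sigma$ exchange $s_N$ and $s_{N-1}$.

**Proposition 5.6.** *The image of $\mathcal E_N$ in $\mathcal E_{N-2}[s_{N-1}^{\pm1},s_N^{\pm1}]$ under $\iota_{N-1}\iota_N$ is stable under $\sigma$.*

*Proof.* We construct a $\sigma$-semilinear automorphism of $\mathcal E_N$ and then compute it after localization.

*Step 1: the curved Rickard complex.* Our weight is orthogonal to $\alpha_N$, so the Rickard complex [CR] for this root is
$$\Theta=\big(\cdots\to F_N^{(2)}E_N^{(2)}\to F_NE_N\to\mathrm{id}\big).$$
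Its terms are bimodules which are projective on both sides. By Cautis, Lauda and Sussan [CLS, §§3–4], it has a second differential $d'$ built from 2-morphisms. It satisfies $d'^2=0$, and $dd'+d'd$ is the sum of the actions of the degree two bubble on the two sides.

By the bubble slides, this bubble acts on $T$ by $\pm(2c_N-c_{N-1})$. We have
$$W=W_0+\tfrac12(s_N-s_{N-1})(2c_N-c_{N-1}),$$
where $W_0$ is $\sigma$-invariant and involves only $c_i$ with $i<N$. These $c_i$ act equally on the two sides of $\Theta$. So, for one choice of sign, $d\pm\frac12(s_N-s_{N-1})d'$ makes $\Theta$ a factorization from $(T,\sigma W)$ to $(T,W)$.

*Step 2: sliding it through.* Since $E_N$ kills $C$ and $C'$, there are weak equivalences $C\star\Theta\to C$ and $\Theta\star\dot C'\to\dot C'$. Strong equivariance gives weak equivalences
$$\Theta\star\mathfrak B\to\Theta\otimes\mathfrak B\cong\mathfrak B\otimes\Theta\leftarrow\mathfrak B\star\Theta.$$

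The conditions defining $\mathcal U_2$ and $\mathcal U_2\setminus\mathcal S_2$ are unchanged when $\alpha_N$ is added to an entry. By (T2), each of the corresponding ideals $J$ satisfies $J\Theta=\Theta J$. So $\Theta$ also passes through $T$, $T_{\mathcal U_2}$ and $T_{\mathcal S_2}$, compatibly with the maps between them.

Create $\Theta$ next to $C$, move it across, and absorb it in $\dot C'$. This replaces $W$ by $\sigma W$ in every slot. We obtain $\sigma$-semilinear automorphisms $\theta$ of the homologies of the three complexes in (5.1) for $p=2$, commuting with the two maps.

*Step 3: computing $\theta$.* Let $\mathsf I_2,\mathsf R_2$ be the bimodules for two successive applications of Section 3. The complex $X(\mathcal S_2)$ is weakly equivalent to the $\star$-product of
$$C\star\mathsf R_2,\qquad\mathsf I_2\star\mathfrak B_i\star\mathsf R_2,\qquad\mathsf I_2\star\dot C'.\tag{5.2}$$
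At $s=0$, each of these has homology in a single degree, where it is the corresponding module or bimodule for $\mathfrak g_{N-2}$.

The map $\iota_{N-1}\iota_N$ is given by (5.1) for $p=2$, followed by identifying each factor in (5.2) with its homology. Indeed, the two successive zigzags and the direct zigzag all receive compatible maps from $X(\mathcal U_1\cap\mathcal U_2)$. By Lemma 5.3, these maps are isomorphisms on localized homology.

The bimodules $\mathsf I_2$ and $\mathsf R_2$ are killed by $E_N$. Passing $\Theta$ through $T_{\mathcal S_2}$ therefore amounts to absorbing it in $\mathsf R_2$ and creating it again from $\mathsf I_2$. So $\theta$ is a product of separate zigzags, one for each factor in (5.2).

By Lemma 5.2, $\theta$ is $\sigma$ composed with degree zero automorphisms of the rank $N-2$ modules and bimodules, independent of $s$. On the two end modules these are scalars. On a crossing bimodule they are given by central elements, since $\mathbb B$ is an equivalence. Insertion in the bar complex is a homotopy moving a central element to the end module, where it acts by a scalar. Thus $\theta$ corresponds to a non-zero multiple of $\sigma$, and $\theta$ preserves $\mathcal E_N$. ∎

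## 6. Stabilization

### 6.1. Towers of lattices

**Lemma 6.1.** *Let $H$ be a graded vector space of dimension $r$, and let $x_1,x_2,\dots$ have degree $1$. Suppose that $\mathcal L_m\subset H[x_1^{\pm1},\dots,x_m^{\pm1}]$ are graded free $\mathbb Q[x_1,\dots,x_m]$-submodules such that:*

- *$\mathcal L_0=H$ and $\mathcal L_m[x_m^{-1}]=\mathcal L_{m-1}[x_m^{\pm1}]$;*
- *$\mathcal L_m$ is stable under $x_{m-1}\leftrightarrow x_m$ for $m\ge2$.*

*Then there are integers $b_i,n_i$ such that, for every $m$, $\mathcal L_m$ has a basis in degrees $b_1+mn_1,\dots,b_r+mn_r$.*

*Proof.* By induction on $m$, the localization of $\mathcal L_m$ at the prime $(x_l)$ is generated by $\mathcal L_1$ written in the variable $x_l$. At every other height one prime it is generated by $H$. A free module is the intersection of these localizations, so $\mathcal L_m$ is symmetric in all the variables.

For $I\subset\{1,\dots,m\}$, let $\mathcal L_I$ be $\mathcal L_{|I|}$ in the variables indexed by $I$. The modules $\mathcal L_I[x_l^{-1}:l\notin I]$ live on the $2^m$ standard charts of $(\mathbb P^1)^m$. They agree on overlaps, and so define a $\mathbb G_m$-equivariant vector bundle.

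Let $d_i(j)$ be the degrees of a basis of $\mathcal L_j$, and put $f_j(\xi)=\sum_i\xi^{d_i(j)}$. By the Atiyah–Bott formula, the equivariant Euler characteristic of the bundle is
$$\sum_{j=0}^m\binom mj\frac{f_j(\xi)}{(1-\xi)^j(1-\xi^{-1})^{m-j}}.$$
This is a Laurent polynomial. Therefore
$$\sum_{j=0}^m(-1)^{m-j}\binom mj\xi^{-j}f_j(\xi)\equiv0\pmod{(1-\xi)^m}.$$

Put $\xi=e^y$ and take the coefficient of $y^p$. We find that the $m$th difference at $0$ of the function $j\mapsto\sum_i(d_i(j)-j)^p$ vanishes for all $m>p$. This function is thus a polynomial of degree at most $p$. By Newton's identities,
$$G(Y,j)=\prod_i\big(Y-d_i(j)+j\big)$$
is a polynomial in $\mathbb Q[Y,j]$ of total degree $r$.

This polynomial splits over $\mathbb Z$ for every integer $j\ge0$. By Hilbert's irreducibility theorem, all its irreducible factors are linear in $Y$. There are $r$ of them, so each has total degree one. Evaluating at $j=0$ and $j=1$ shows that their coefficients are integers. ∎

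### 6.2. Proofs of the main theorems

*Proof of Theorem A.* The first assertion was proved in Section 2.3. By Theorem 4.5 and Corollary 5.5, we can choose $N_0$ so that $\dim\bar H_N^\lambda(K)$ is constant for $N\ge N_0$. Then every $\mathcal E_N$ is free.

Use the maps $\iota$ to embed $\mathcal E_{N_0+m}$ in $\mathcal E_{N_0}[s_{N_0+1}^{\pm1},\dots,s_{N_0+m}^{\pm1}]$. Decompose by bidegree modulo $(2,2)$. By Propositions 5.4 and 5.6, each summand satisfies the hypotheses of Lemma 6.1. Hence the fiber of $\mathcal E_N$ at $0$ has a basis whose bidegrees are fixed vectors plus fixed integer multiples of $(2N,2N)$.

By (T5), $\bar H^\lambda_N(K)$ differs from this fiber by a constant shift and by $\Sigma^{vN}$ for some integer $v$. At $q=1$, the Euler characteristic of the fiber is independent of $N$, and $Z_N^\lambda(K)=1$. So $v$ is even. This gives $\mathcal P^\lambda(K)$.

A Laurent polynomial is determined by its specializations at $a=(qt)^{2N}$ for large $N$. Therefore $\mathcal P^\lambda(K)$ is unique, is a knot invariant, and specializes to $Z^\lambda(K;a,q)$ at $t=-1$. ∎

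*Proof of Theorem B.* Monotonicity is Corollary 5.5.

The columns of $\lambda+\lambda'$ are those of $\lambda$ together with those of $\lambda'$. This divides the components of the cable into two groups. Put $z_a=0$ on the first group and $z_a=z$ on the second. In types A and D, the relations are invariant under translating all dots. So each factor of $C$ and $C'$ deforms flatly, and by Lemma 2.2 so does (2.2). By semicontinuity, $\dim\bar H_N^{\lambda+\lambda'}(K)$ is at least the dimension of the homology at $z=1$.

At $z=1$, the proof of Lemma 2.2 shows that every dot has eigenvalue $0$ or $1$. Strands with different eigenvalues are exchanged by invertible intertwiners. Hence KLR induction gives a Morita equivalence between $R'$ and $R'_0\otimes R'_1$, the algebras for the two groups, summed over the possible weights. Here we use that an induced module has no word beginning with a black letter exactly when neither factor does.

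Under this equivalence, the projectives for a red order correspond to those for the two induced orders. Crossings between the groups therefore become the identity. Factors of $C$ and $C'$ from different groups commute. After translating the dots of $R_1'$ back, the complex is the tensor product of the complexes (2.2) for $\lambda$ and $\lambda'$. Thus
$$\dim\bar H_N^{\lambda+\lambda'}(K)\ge\dim\bar H_N^{\lambda}(K)\cdot\dim\bar H_N^{\lambda'}(K).$$
Taking $N$ large completes the proof. ∎
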